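\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,array}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hnr}{H^3_{nr}}

\begin{document}
\title{Integral Hodge classes on fourfolds\\ fibered in Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
The integral Hodge conjecture in degree $4$ holds for fourfolds fibered over a curve in cubic threefolds or in intersections of two quadrics, by work of Voisin completed by Colliot-Th\'el\`ene and Pirutka. We determine all the smooth Fano threefolds for which such a statement is true. For $92$ of the $105$ deformation families it is true, whatever the singular fibers are. Every member of the other $13$ families is a fiber of a fourfold on which the conjecture fails. We also show that it can fail for smooth fibrations in rational threefolds.
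\end{abstract}

\section{Introduction}

For a smooth complex projective variety $X$, let $Z^4(X)$ be the group of integral Hodge classes of degree $4$ modulo classes of algebraic cycles. Our starting point is the following result.

\begin{theo}[\cite{V13}, \cite{CT12}, \cite{CTP}]\label{known}
Let $X$ be a smooth projective fourfold with a morphism onto a smooth projective curve, whose general fiber is a smooth cubic threefold or a smooth intersection of two quadrics in $\PP^5$. Then $Z^4(X)=0$.
\end{theo}

Voisin \cite{V13} proved this when the singular fibers are nodal, using families of curves whose Abel-Jacobi map has rationally connected fibers. The condition on singular fibers was removed by Colliot-Th\'el\`ene \cite{CT12} for intersections of two quadrics, and by Colliot-Th\'el\`ene and Pirutka \cite{CTP} for cubics. Arbitrary rationally connected fibers cannot be allowed, in view of the examples of Voisin \cite{V15} and Schreieder \cite{Sch}. Theorem \ref{known} concerns two of the $105$ families of smooth Fano threefolds, which suggests the following question.

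\begin{question}\label{question}
Which smooth Fano threefolds $Y$ have property {\rm (H)} below?

{\rm (H)} If $X$ is a smooth projective fourfold, and $Y$ is a scheme-theoretic fiber of a morphism from $X$ onto a smooth projective curve, then $Z^4(X)=0$.
\end{question}

We use the standard numbering of the families \cite{IP}, \cite{MM}. We write $Q$ for the quadric threefold, $W$ for the divisor of bidegree $(1,1)$ in $\PP^2\times\PP^2$, and $V_d$ for a del Pezzo threefold of degree $d$. A Fano threefold will be called \emph{exceptional} if it belongs to one of the following $13$ families.

\begin{center}
\begin{tabular}{ll}
1-1, \dots, 1-5 & Picard number $1$, index $1$, and $-K_Y^3=2,4,6,8,10$\\
1-11, 1-12 & $V_1$ and $V_2$\\
2-1, 2-3 & blow-ups of $V_1$ and $V_2$ along an elliptic curve\\
2-2 & double covers of $\PP^1\times\PP^2$ branched in bidegree $(2,4)$\\
2-6 & divisors of bidegree $(2,2)$ in $\PP^2\times\PP^2$, double covers of $W$\\
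2-8, 3-1 & double covers of $V_7$ and $(\PP^1)^3$ branched along a $K3$ surface
\end{tabular}
\end{center}

Our main result answers Question \ref{question} completely.

\begin{theo}\label{main}
A smooth complex Fano threefold has property {\rm (H)} if and only if it is not exceptional.
\end{theo}

We prove both implications in a more precise form. For the first one, as in \cite{CTP}, we work with the generic fiber.

\begin{theo}\label{positive}
Let $k$ be the function field of a complex curve, and let $Y$ be a smooth Fano threefold over $k$ which is geometrically not exceptional. Then $\Hnr(k(Y)/k,\Q/\Z)=0$.
\end{theo}

\begin{theo}\label{negative}
{\rm (i)} Every exceptional Fano threefold is a fiber of a morphism $X\to\Gamma$ from a smooth projective fourfold to a curve, such that $Z^4(X)$ has an element of order $2$.

{\rm (ii)} In each exceptional family there is a member $V$ for which such a morphism can be chosen smooth, with all fibers isomorphic to $V$.

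{\rm (iii)} There is a smooth projective rational threefold $V$ with the property in {\rm (ii)}.
\end{theo}

\begin{rema}
The nonexceptional Fano threefolds are rational or birational to a cubic threefold \cite{IP}. Part (iii) shows that this does not by itself imply Theorem \ref{positive}. The birational maps need not be defined over $k$, and the answer depends on the $k$-form of the threefold.
\end{rema}

Let us say what is used in the proof of Theorem \ref{positive}. The case of cubics is taken from \cite{CTP}. Many families reduce quickly to the rationality results of Kuznetsov and Prokhorov \cite{KP}, or to Cao's theorem on del Pezzo surfaces of degree at least $5$ \cite{Cao}. The main work concerns the remaining ones.

In Picard number $1$, we combine Kuznetsov's results \cite{Ku04}, \cite{Ku22} with an argument on twisted bundles borrowed from Lieblich's work on the period-index problem \cite{Li}. For the families 2-12, 3-3 and 3-9, we prove Galois descent for $1$-cycles on the conic bundles $y_1^2-ay_2^2=f(x_0,x_1,x_2)$, where $f$ is a quartic. These were shown to be irrational over $k$ by Benoist and Wittenberg \cite{BW}. For the families 4-1 and 4-2, we construct fibrations in forms of quadric surfaces.

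The proof of Theorem \ref{negative} starts from a Brauer class on the branch surface of a double cover. It uses a specialization argument of the kind found in \cite{BO} and \cite{CT19}, which goes back to Gabber.

Section \ref{prel} collects the results on unramified cohomology that we need. Theorem \ref{positive} is proved in Section \ref{secpos}, and Theorem \ref{negative} in Section \ref{secneg}.

\section{Preliminaries on unramified cohomology over the function field of a curve}\label{prel}

In this section and the next one, $k=\C(\Gamma)$ is the function field of a smooth projective connected curve, $G=\mathrm{Gal}(\bar k/k)$, and $\bar Y=Y\times_k\bar k$. Finite extensions of $k$ are fields of the same kind. For a geometrically integral $k$-variety $Y$, we set
$$\Hnr(Y/k):=\Hnr(k(Y)/k,\Q/\Z).$$
This is the group of classes in $H^3(k(Y),\Q/\Z)$ with zero residue at all discrete valuations trivial on $k$. Tate twists are omitted, since all our fields contain $\C$. The following standard facts will be used freely.

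\begin{enumerate}
\item The group $\Hnr(Y/k)$ is a stable birational invariant, and vanishes if $Y$ is $k$-rational. For a finite extension $k'/k$, the kernel of the restriction to $\Hnr(Y_{k'}/k')$ is killed by $[k':k]$.
\item The field $k$ is $C_1$. Hence $\Br k=0$, and the norm from any finite extension is surjective. A simple sheaf on a projective variety $\bar Y$ whose isomorphism class is $G$-invariant is defined over $k$. In particular $\Pic Y=(\Pic\bar Y)^G$. If $Y$ is Fano, the contraction of a $G$-stable face of the Mori cone of $\bar Y$ is therefore defined over $k$.
\item A geometrically rationally connected $k$-variety has a dense set of $k$-points \cite{GHS}, \cite{KMM}.
\item A form $S$ of $\PP^2$ or of $\PP^1\times\PP^1$ is $\PP^2_k$ or a $k$-rational quadric in $\PP^3_k$. It satisfies $\Br S=0$, because $\Pic\bar S$ is a permutation module. So a smooth conic bundle over $S$ is $k$-rational.
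\end{enumerate}

\begin{theo}[Colliot-Th\'el\`ene--Voisin \cite{CTV}, Voisin \cite{V06}]\label{ctv}
Let $X$ be a smooth complex projective variety with $CH_0(X)$ supported on a surface. Then $Z^4(X)\cong\Hnr(\C(X)/\C,\Q/\Z)$. These groups vanish if $X$ is a uniruled threefold.
\end{theo}

This applies to any fibration $X\to\Gamma$ whose generic fiber $Y$ is geometrically rationally connected, and gives an inclusion
\begin{equation}\label{incl}
Z^4(X)\subset\Hnr(Y/k).
\end{equation}
We have three vanishing criteria for the group on the right.

\begin{theo}[{\cite[\S8]{CTV}, \cite{CT15}; see \cite[\S4]{CTP}}]\label{descent}
Let $Y$ be a smooth projective geometrically rational $k$-variety. If $CH^2(Y)\to CH^2(\bar Y)^G$ is surjective, then $\Hnr(Y/k)=0$.
\end{theo}

\begin{theo}[{Cao \cite[\S5]{Cao}}]\label{cao}
Let $F$ be the function field of a complex surface, and $S$ a del Pezzo surface of degree at least $5$ over $F$. Then $\Hnr(F(S)/F,\Q/\Z)=0$. In particular, if $k\subset F$ and $k(Y)=F(S)$, then $\Hnr(Y/k)=0$.
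\end{theo}

\begin{theo}[{Colliot-Th\'el\`ene--Pirutka \cite[Th\'eor\`eme 1.2]{CTP}}]\label{cubic}
If $Y\subset\PP^4_k$ is a smooth cubic threefold, then $\Hnr(Y/k)=0$.
\end{theo}

\section{On codimension $2$ cycles on Fano threefolds over $\C(\Gamma)$}\label{secpos}

\subsection{Picard number one}

\begin{prop}\label{rankone}
Theorem \ref{positive} holds when $\bar Y$ has Picard number $1$.
\end{prop}

We need a descent statement for twisted bundles. Its proof follows the method of \cite{Li}.

\begin{lemm}\label{twisted}
Let $C$ be a smooth projective geometrically connected $k$-curve of genus at least $2$, and let $\mathcal A$ be an Azumaya algebra on $C$. Then the map $K_0(C,\mathcal A)\to K_0(\bar C,\bar{\mathcal A})^G$ is surjective.
\end{lemm}

\begin{proof}
By Tsen's theorem, $\bar{\mathcal A}\cong\mathcal End(E)$ for a vector bundle $E$ on $\bar C$. Tensoring with $E$ identifies $K_0(\bar C)=\Z\oplus\Pic\bar C$ with $K_0(\bar C,\bar{\mathcal A})$, and stable bundles with stable $\bar{\mathcal A}$-modules.

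Let $v$ be an invariant class. After adding a multiple of $[\mathcal A]$, we may assume that it corresponds to a pair $(r,\Lambda)$ with $r\geq2$. The coarse moduli scheme of geometrically stable $\mathcal A$-modules is defined over $k$ (see \cite{Li}). The locus of modules of class $v$ is closed and $G$-stable, so it is defined over $k$ as well. Over $\bar k$, this locus is the moduli space of stable bundles of rank $r$ and determinant $\Lambda$, which is nonempty, irreducible and unirational. It therefore has a $k$-point. The corresponding $\bar{\mathcal A}$-module is simple and its isomorphism class is invariant, so it descends to $C$ since $\Br k=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rankone}]
There are ten families to consider: $\PP^3$, $Q$, $V_3$, $V_4$, $V_5$, and the threefolds of index $1$ and genus $7,8,9,10,12$. The case of $V_3$ is Theorem \ref{cubic}.

Assume that $Y$ has genus $8$. The Mukai bundle $\mathcal U$ of rank $2$, which embeds $\bar Y$ as a linear section of $G(2,6)$, is unique and simple. Hence it is defined over $k$. The five linear equations of $Y$ then form a space of skew forms over $k$, whose Pfaffian defines a cubic threefold $Y'\subset\PP^4_k$. By \cite[\S2]{Ku04}, $Y'$ is smooth, and $\PP(\mathcal U)$ and the projectivized bundle of kernels on $Y'$ map birationally onto the same hypersurface of $\PP^5$. These maps are defined over $k$. Thus $Y$ is stably $k$-birational to $Y'$, and Theorem \ref{cubic} applies.

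In the eight other cases $\bar Y$ is rational. By \cite[Theorems 1.1 and 1.3]{Ku22}, $D^b(Y)$ has a $k$-linear semiorthogonal decomposition, each component of which is a twisted derived category either of $\mathrm{Spec}\,k$ or of a smooth projective curve of genus $2$, $3$ or $7$. This decomposition commutes with extension of scalars, so it induces compatible direct sum decompositions of $K_0(Y)$ and of the $G$-module $K_0(\bar Y)$. By Lemma \ref{twisted} and the vanishing of $\Br k$, the map $K_0(Y)\to K_0(\bar Y)^G$ is surjective.

Let $F^\bullet$ be the filtration of $K_0(\bar Y)$ by codimension of support. As $CH_0(\bar Y)=\Z$, there is an exact sequence of $G$-modules
$$0\to\Z\to F^2K_0(\bar Y)\xrightarrow{\,-c_2\,}CH^2(\bar Y)\to0.$$
Since $H^1(G,\Z)=0$, any $\zeta\in CH^2(\bar Y)^G$ lifts to an invariant element of $F^2K_0(\bar Y)$. This element comes from some $x\in K_0(Y)$, and $-c_2(x)\in CH^2(Y)$ maps to $\zeta$. We conclude by Theorem \ref{descent}.
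\end{proof}

\subsection{Conic bundles with geometrically split discriminant cover}

Let $Y\to S$ be a conic bundle with $Y$ smooth, whose discriminant curve $C$ is smooth and geometrically connected. The components of the singular fibers define an \'etale double cover of $C$. We say that the conic bundle is \emph{of norm type} if this cover splits over $\bar k$.

\begin{lemm}[{compare \cite{KP}}]\label{normtype}
Let $Y\to S$ be of norm type, where $S$ is $\PP^2_k$ or a smooth quadric in $\PP^3_k$. Assume that $C$ is cut out on $S$ by a form $f$ of even degree. Then $Y$ is birational over $S$ to the conic bundle $y_1^2-ay_2^2=f$, for some $a\in k^*$.
\end{lemm}

\begin{proof}
A double cover of $C$ which splits over $\bar k$ is given by a constant $a\in k^*/k^{*2}$. The Brauer class of the generic fiber and the symbol $(a,f/x_0^{\deg f})$ then have the same residues on $S$. As $\Br S=0$, they are equal, so the two conics over $k(S)$ are isomorphic.
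\end{proof}

\begin{prop}\label{quartic}
Let $Y\to\PP^2_k$ be a conic bundle of norm type whose discriminant $C=\{f=0\}$ has degree $4$. Then $\Hnr(Y/k)=0$.
\end{prop}

\begin{proof}
By Lemma \ref{normtype}, we may take for $\pi:Y\to\PP^2_k$ the smooth projective threefold $y_1^2-ay_2^2=fz^2$ in a $\PP^2$-bundle over $\PP^2$. If $a$ is a square, $Y$ is rational. Otherwise let $L=k(\sqrt a)$, and let $\sigma$ be its nontrivial automorphism. Over $L$ the equation becomes
$$uv=fz^2,\qquad u=y_1+\sqrt a\,y_2,\quad v=u^\sigma.$$
We have two conjugate sections $E=\{z=u=0\}$ and $E'=\{z=v=0\}$. We also have $\pi^*C=R+R'$, where $R=\{u=f=0\}$ and $R'=\{v=f=0\}$ are conjugate ruled surfaces over $C$. For $\zeta\in CH^2(\bar Y)$, put
$$d(\zeta)=\deg\pi_*\zeta,\qquad M(\zeta)=\pi_*(\zeta\cdot R),\qquad M'(\zeta)=\pi_*(\zeta\cdot R').$$
Here the intersections are taken in $CH_0(\bar R)$ and $CH_0(\bar R')$, so that $M(\zeta)$ and $M'(\zeta)$ lie in $\Pic\bar C$. The projection formula gives $M(\zeta)\otimes M'(\zeta)=\cO_C(d(\zeta))$.

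The map $(u:z)=(fz:v)$ presents $\bar Y$ as the blow-up of a $\PP^1$-bundle over $\PP^2$ along a copy of $C$. Its exceptional divisor is $R$, which is disjoint from $E'$. So $CH^2(\bar Y)$ is generated by a line in $E'$, a fiber $\varphi$ of $\pi$, and the sums $\sum n_cR_c$ of rulings of $R$. Such a sum depends only on the class of $\sum n_cc$ in $\Pic\bar C$. The values of $(d,M)$ on these generators are $(1,\cO_C)$, $(0,\cO_C)$ and $(0,\cO_C(-\sum n_cc))$. Hence the kernel of $(d,M)$ is $\Z\varphi$, and $\varphi$ is defined over $k$.

If $\zeta$ is $G$-invariant, then $M(\zeta)\in\Pic C_L$ and $M'(\zeta)=M(\zeta)^\sigma$. Thus $\deg M(\zeta)=2d(\zeta)$, and $M(\zeta)$ belongs to the group
$$\Pi=\{M\in\Pic C_L:\ M\otimes M^\sigma\cong\cO_C(d)\ \text{for some}\ d=d(M)\in\Z\}.$$
Let $\Pi_0\subset\Pi$ be the image of $CH^2(Y)$. By Theorem \ref{descent}, it is enough to show that $\Pi_0=\Pi$. This follows from the next two lemmas.
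\end{proof}

For $M\in\Pi$, the norm of $M$ is isomorphic to $\cO_C(d)$ over $k$, because $\Pic C\to\Pic C_L$ is injective. We fix such an isomorphism. Two sections $s,t$ of $M$ then have a product $st^\sigma\in H^0(C_L,\cO_C(d))$, and $(st^\sigma)^\sigma=ts^\sigma$.

\begin{lemm}\label{even}
If $M\in\Pi$ and $d(M)$ is even, then $M\in\Pi_0$.
\end{lemm}

\begin{proof}
The sum of a line in $E$ and of its conjugate shows that $\cO_C(1)\in\Pi_0$. For $p\in C(L)$, the sum of $R_p$ and of its conjugate shows that $\cO_C(p^\sigma-p)\in\Pi_0$. We may therefore assume that $d(M)=2$ and $M\not\cong\cO_C(1)=\omega_C$. Then $\deg M=4$ and $h^0(M)=2$.

Suppose that $|M|$ has a base point $q$. As $C$ is a smooth plane quartic, $M\cong\cO_C(1)(q-p)$ with $p\neq q$. The points $p,q$ are determined by $M$, hence defined over $L$. We have $q+q^\sigma\sim p+p^\sigma$, and $C$ is not hyperelliptic, so $q=p^\sigma$. Thus $M\in\Pi_0$.

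Suppose now that $|M|$ has no base point, and let $s_1,s_2$ be a basis of $H^0(M)$. The products $q_{ij}=s_is_j^\sigma$ are quadratic forms on $\PP^2_L$ with $q_{ij}^\sigma=q_{ji}$. Their determinant vanishes on $C$, so
$$q_{12}q_{21}-q_{11}q_{22}=cf,\qquad c\in k.$$
If $c$ were zero, unique factorization would give $q_{ij}=\alpha_i\beta_j$ for some forms $\alpha_i,\beta_j$. The functions $\alpha_1/\alpha_2=s_1/s_2$ and $\beta_1/\beta_2=s_1^\sigma/s_2^\sigma$ are not constant on $C$, so these forms would be linear. The degree $4$ map $s_1/s_2$ would then be given by a pencil of lines, contradicting $M\not\cong\cO_C(1)$. Hence $c\neq0$. Since $c$ is a norm from $L$, we can rescale $s_1$ so that $c=1$.

The equations
$$q_{11}=0,\qquad z=1,\qquad u=q_{12},\qquad v=q_{21}$$
now define a curve $\zeta\subset Y$ over $k$, isomorphic to a plane conic and hence Cohen--Macaulay. Its scheme-theoretic intersection with $R$ is the subscheme $s_1s_1^\sigma=s_1s_2^\sigma=0$ of $C_L$, which is the divisor of $s_1$. Therefore $M(\zeta)=M$.
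\end{proof}

\begin{lemm}\label{odd}
If $d(M)$ is odd for some $M\in\Pi$, then it is odd for some $M\in\Pi_0$.
\end{lemm}

\begin{proof}
It suffices to find an integral curve $B\subset\PP^2_k$ of odd degree such that $f$, once dehomogenized, is a norm from $k(B)\otimes_kL$ to $k(B)$. Indeed, $B$ then lifts birationally to $Y$. After twisting by $\cO_C(1)$, we are given $M\in\Pi$ with $d(M)=1$, so $\deg M=2$.

If $M$ has a nonzero section $s$, with divisor $D$, let $B$ be the $k$-line $ss^\sigma=0$. The restriction of $f$ to $B$ has divisor $D+D^\sigma$. It is thus equal to $c\,ww^\sigma$, with $w$ a binary quadratic form over $L$ and $c\in k^*$. As $c$ is a norm, we are done.

Assume that $H^0(M)=0$. We first write $f$ as a hermitian determinant, as in the real case \cite{Vi}. By \cite[Proposition 3.1]{Be}, there is a resolution on $\PP^2_L$
$$0\to\cO(-1)^4\xrightarrow{\,A\,}\cO^4\to M(1)\to0,$$
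and $\det A$ is proportional to $f$. By duality, the cokernel of ${}^tA$ is $M^{-1}(2)\cong M^\sigma(1)$. So $A^*:={}^tA^\sigma$ also has cokernel $M(1)$. Consequently the pairs $(P,P')$ of constant matrices with $PA=A^*P'$ form a one-dimensional $L$-vector space, isomorphic to $\mathrm{End}(M)$, and a nonzero pair consists of invertible matrices. This space carries the semilinear involution $(P,P')\mapsto(P'^*,P^*)$, which has a nonzero fixed vector by Hilbert's Theorem 90. For this vector, $h=PA$ satisfies $h^*=h$, and $\det h=cf$ with $c\in k^*$.

The coefficients of $x_0,x_1,x_2$ in $h$ define three quadratic forms on the $k$-vector space $L^4$, of dimension $8$. By the Tsen--Lang theorem they have a common nontrivial zero. Taking it as the first vector of a basis $e_1,\dots,e_4$, we get $h_{11}=0$. The linear forms $h_{12},h_{13},h_{14}$ span a space of dimension at least $2$, since $\det h$ is nonzero and irreducible. We may assume that $h_{12}$ and $h_{13}$ are independent.

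The upper left $3\times3$ minor of $h$ is a cubic form over $k$, possibly zero. It vanishes on some integral $k$-curve $B$ of odd degree. As the degree is odd, $B\neq C$ and $k(B)\otimes_kL$ is a field. Over this field, $h$ is a nondegenerate hermitian form of rank $4$, whose restriction to $\langle e_1,e_2,e_3\rangle$ has a nonzero vector $r$ in its kernel. The forms $h_{12},h_{13}$ do not both vanish on $B$, so $r$ is not proportional to $e_1$. The plane $\langle e_1,r\rangle$ is thus totally isotropic. Hence $h$ is hyperbolic over $k(B)$, and its determinant $cf$ is a norm. So is $f$.
\end{proof}

\subsection{Two families of Picard number four}

\begin{prop}\label{fourone}
If $\bar Y$ is a smooth divisor of multidegree $(1,1,1,1)$ in $(\PP^1)^4$, then $\Hnr(Y/k)=0$.
\end{prop}

\begin{proof}
The four projections to $\PP^1$ generate the nef cone of $\bar Y$, so $G$ permutes them (see \cite[\S2]{KP}). Thus $Y$ is a divisor in the Weil restriction $R_{L/k}\PP^1$, for an \'etale algebra $L$ of degree $4$. If $G$ fixes one index, the projection to the three other factors is birational, and $Y$ is $k$-rational. This always happens over an extension of degree $1$, $2$ or $4$. Hence $\Hnr(Y/k)$ is killed by $4$, and we may replace $k$ by any extension of odd degree.

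We first show that we may assume that $Y$ contains the diagonal $\PP^1_k\subset R_{L/k}\PP^1$. Choose a $k$-point of $Y$ at which the four projections to $(\PP^1)^3$ are \'etale, and move it to $(\infty,\infty,\infty,\infty)$ by $PGL_2(L)$. In the affine coordinates $y_1,\dots,y_4$ over $\bar k$, the equation of $Y$ has degree at most $1$ in each variable. It has no term $y_1y_2y_3y_4$, and its four cubic coefficients are nonzero. So the closure in $\PP^4_k$ of this affine part is a cubic threefold $V$, whose section at infinity is Cayley's four-nodal cubic surface. In particular $V$ has isolated singularities.

Call a line of $\bar V$ \emph{good} if it is not at infinity and no $y_i$ is constant on it. We claim that the other lines form a family of dimension at most $1$. The Cayley cubic contains finitely many lines. If $y_i$ is constant on an affine line, then so is a second coordinate $y_j$, because the point at infinity of the line lies on the Cayley cubic. The line is then contained in a fiber of $(y_i,y_j)$. No such fiber is a plane, as $Y$ is smooth, and the general one is a smooth conic. This proves the claim.

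A general hyperplane section of $V$ over $k$ is therefore a smooth cubic surface all of whose $27$ lines are good. After an extension of odd degree, one of them is defined over $k$. It is of the form $y=b+cs$, with $b\in L$ and $c\in L^*$, and the substitution $y\mapsto(y-b)/c$ turns it into the diagonal.

The group $PGL_{2,k}$ acts freely on the open set $U\subset R_{L/k}\PP^1$ of quadruples of distinct points. The quotient is a $k$-curve $B$, and $U\to B$ is geometrically the cross-ratio. The map $Y\cap U\to B$ is dominant, because the orbit closures
$$(y_1-y_2)(y_3-y_4)=\lambda(y_1-y_3)(y_2-y_4)$$
are singular along the diagonal, while $Y$ is smooth. Identify the geometric orbit of $(p_1,\dots,p_4)$ with the complement of $\{\det=0\}$ in the space $\PP^3$ of $2\times2$ matrices. If $\Phi$ is the multilinear form defining $Y$, then $Y$ meets this orbit along the quartic
$$\Phi(gp_1,\dots,gp_4)=0.$$
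This quartic vanishes on matrices of rank $1$, since $Y$ contains the diagonal. So it is the product of $\det g$ and of a quadratic form.

The generic fiber of $U\to B$ is a $PGL_2$-torsor, and by twisting it is open in a form of $\PP^3$. The generic fiber of $Y\cap U\to B$ is thus open in a surface of geometric degree at most $2$ in this form. Let $F$ be the algebraic closure of $k(B)$ in $k(Y)$. Then $k(Y)$ is the function field of an $F$-form of a plane, of a smooth quadric, or of a quadric cone. In the last case the surface is birational to the product of a conic with $\PP^1$. In all cases Theorem \ref{cao} applies.
\end{proof}

\begin{prop}\label{fourtwo}
Let $Y\to S$ be a conic bundle of norm type over a form of $\PP^1\times\PP^1$, with discriminant of bidegree $(2,2)$. Then $\Hnr(Y/k)=0$.
\end{prop}

\begin{proof}
By Lemma \ref{normtype}, $Y$ is birational to an intersection of two quadrics
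$$Y'=\{q_1(x)=0,\ y_1^2-ay_2^2=q_2(x)\}\subset\PP^5_k,$$
where $q_1$ is the equation of $S$. The general quadric $Q_t$ of the pencil is smooth. Let $p$ be a smooth $k$-point of $Y'$. The lines of $Q_t$ through $p$ are parameterized by a smooth quadric surface. A general such line meets $Y'$ in exactly one further point, and this point determines the line and $t$. This classical construction makes $Y'$ birational to a quadric surface over $k(t)$, so Theorem \ref{cao} applies.
\end{proof}

\subsection{Application: integral Hodge classes on fibrations in Fano threefolds}

We use the following two facts from the classification of Mori and Mukai \cite{MM}, \cite{MM2}. First, a Fano threefold of Picard number at least $2$ is the blow-up of a smooth Fano threefold along a smooth curve, unless it is one of the following:
\begin{itemize}
\item an exceptional threefold of family 2-2, 2-6, 2-8 or 3-1;
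\item a $\PP^1$-bundle over $\PP^2$ (2-24, 2-32, 2-34, 2-35, 2-36) or over $\PP^1\times\PP^1$ (3-27, 3-31);
\item a double cover of $\PP^1\times\PP^2$ branched in bidegree $(2,2)$ (2-18);
\item a conic bundle over $\PP^1\times\PP^1$ with discriminant of bidegree $(2,5)$ (3-2).
\end{itemize}
Second, the only Fano threefolds obtained by blowing up a curve in an exceptional one are those of the families 2-1 and 2-3.

We also need to know how $G$ can act on $\Pic\bar Y$. Matsuki \cite{Ma} defines the Weyl group of a Fano threefold. It consists of the automorphisms of the Picard group which fix the canonical class and preserve the decomposition, into nef cones of minimal models, of the movable cone of the total space of the canonical bundle. These data are intrinsic, so $G$ acts through the Weyl group.

The Weyl groups are computed in \cite{Ma}; see \cite[Table 1 and \S4]{Sh} for the list and for generators. Among the nonexceptional threefolds, the Weyl group is nontrivial only for the products of $\PP^1$ with a del Pezzo surface of degree at most $7$, for the six families
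\begin{equation}\label{six}
\text{2-12,\quad 2-21,\quad 2-32,\quad 3-13,\quad 3-27,\quad 4-1,}
\end{equation}
and for the families in the table below. In the table it is $\mathfrak S_3$ for 4-6 and 5-1, $(\Z/2)^2$ for 4-2, and $\Z/2$ otherwise. It consists of the permutations of the objects in the last column, and so it preserves the morphism in the middle column.

\begin{center}\small
\begin{tabular}{|p{2.2cm}|p{6.2cm}|p{2.9cm}|}
\hline
Family & Morphism & Objects permuted\\ \hline
3-25, 4-6 & blow-up of $\PP^3$ along two, three disjoint lines & the lines\\ \hline
4-12, 5-2 & blow-up of $\PP^3$ along one, two lines, then along two fibers of one exceptional divisor & the two fibers\\ \hline
3-10, 3-19, 3-20 & blow-up of $Q$ along two conics, two points, two lines & the two centers\\ \hline
4-4 & blow-up of $Q$ at two points, then along a conic through them & the two points\\ \hline
5-1 & blow-up of $Q$ along a conic, then along three exceptional fibers & the three fibers\\ \hline
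3-7, 4-7 & blow-up of $W$ along an intersection of two $(1,1)$-divisors, or along curves of bidegrees $(1,0)$ and $(0,1)$ & the factors of $\PP^2\times\PP^2$\\ \hline
4-8, 4-3, 4-13 & blow-up of $(\PP^1)^3$ along a curve of tridegree $(1,1,n)$, $n=0,2,3$ & the first two factors\\ \hline
3-17, 3-31 & $\PP^1$-bundle over $\PP^1\times\PP^1$ & the factors of the base\\ \hline
3-3, 3-9 & conic bundle of norm type over $\PP^2$, with quartic discriminant & the two divisors over the discriminant\\ \hline
4-2 & conic bundle of norm type over $\PP^1\times\PP^1$, with discriminant of bidegree $(2,2)$ & these two divisors; the factors of the base\\ \hline
\end{tabular}
\end{center}

The conic bundles in the last two rows are of norm type for the following reasons. A member of 3-3 is a divisor of tridegree $(1,1,2)$ in $\PP^1\times\PP^1\times\PP^2$, and each singular fiber over $\PP^2$ has one component in each ruling of $\PP^1\times\PP^1$. A member of 3-9 or 4-2 is the blow-up of a $\PP^1$-bundle along a smooth curve contained in a section.

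\begin{proof}[Proof of Theorem \ref{positive}]
We argue by induction on the Picard number of $\bar Y$, starting from Proposition \ref{rankone}. In particular, we are done whenever $\bar Y$ has a nontrivial $G$-stable birational contraction onto a smooth nonexceptional Fano threefold.

Suppose that $G$ acts trivially on $\Pic\bar Y$. All contractions are then defined over $k$, and only the threefolds listed at the beginning of this subsection remain. The $\PP^1$-bundles are $k$-rational. A member of 2-18 is fibered over $\PP^1_k$ in quadric surfaces. A member of 3-2 is fibered over one factor of $\PP^1\times\PP^1$ in conic bundles with two singular fibers, which are del Pezzo surfaces of degree $6$. Theorem \ref{cao} applies to both.

Suppose that $G$ acts nontrivially. If $\bar Y$ is the product of $\PP^1$ with a del Pezzo surface of degree at most $7$, the two projections are $G$-stable, so $Y=\PP^1_k\times S$. The surface $S$ has a $k$-point and $CH^2(\bar S)=\Z$, so Theorem \ref{descent} gives $\Hnr(Y/k)=\Hnr(S/k)=0$.

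If $\bar Y$ is in the table, the indicated morphism is defined over $k$. The first seven rows are settled by induction. In the eighth, $Y$ is $k$-rational. The last two rows are covered by Propositions \ref{quartic} and \ref{fourtwo}.

We are left with the list (\ref{six}). The family 4-1 is Proposition \ref{fourone}. A form of 3-27, that is, of $(\PP^1)^3$, is a Weil restriction of $\PP^1$ and is $k$-rational. For 3-13, if $G$ fixes one of the three contractions onto $W$, induction applies. In all remaining cases $\Pic Y$ has rank $1$. Since $Y(k)\neq\emptyset$, \cite[Theorem 1.2]{KP} shows that $Y$ is $k$-rational for the families 2-21, 2-32 and 3-13. For 2-12, choose a $k$-point lying on no line. By \cite{KP} (see \S1.2 there), the link centered at this point ends with a conic bundle over $\PP^2_k$ with smooth quartic discriminant, whose discriminant cover splits over a quadratic extension of $k$. Proposition \ref{quartic} concludes the proof.
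\end{proof}

If one fiber of $X\to\Gamma$ is a smooth nonexceptional Fano threefold, the geometric generic fiber is a smooth Fano threefold of the same family. Theorem \ref{positive} and (\ref{incl}) give $Z^4(X)=0$. This proves one implication of Theorem \ref{main}. The other one is Theorem \ref{negative}(i).

\section{Twisted double covers and nonalgebraic classes}\label{secneg}

In this section, cohomology is \'etale with coefficients $\Z/2$ unless otherwise indicated. For a field $F\supset\C$, the map $H^3(F)\to H^3(F,\Q/\Z)$ is injective by the Merkurjev--Suslin theorem.

\subsection{Construction of classes over $\C(t)$}

\begin{prop}\label{twist}
Let $Z$ be a smooth connected complex threefold, and let $V\to Z$ be a double cover $w^2=f$, branched along a smooth connected projective surface $D$. Assume that
\begin{equation}\label{ineq}
b_2(D)-\rho(D)>\dim H^4(Z).
\end{equation}
Let $V^t$ be the double cover $w^2=tf$ of $Z_{\C(t)}$. Then some class $\eta\in H^3(V^t)$ is nonzero in the cohomology of the function field of $V^t$.
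\end{prop}

\begin{proof}
The image of $H^2(D)$ in $H^2(\C(D))$ is the $2$-torsion of $\Br D$, which has dimension at least $b_2(D)-\rho(D)$. By (\ref{ineq}), the kernel of the Gysin map $H^2(D)\to H^4(Z)$ contains a class $\beta$ which is nonzero in $H^2(\C(D))$. By the Gysin sequence, $\beta$ is the residue of some $\gamma\in H^3(Z\setminus D)$. In particular, $\gamma$ is nonzero in $H^3(\C(Z))$.

The map $V^t\to Z$ has ramification index $2$ along $D$. The pull-back of $\gamma$ thus has residue $2\beta=0$, and extends to a class $\eta\in H^3(V^t)$. Since $t=w^2/f$, the function field of $V^t$ is the purely transcendental extension $\C(Z)(w)$ of $\C(Z)$. Hence $\gamma$ remains nonzero in it.
\end{proof}

\begin{lemm}\label{members}
Each exceptional family has a member $V$ with an involution, whose quadratic twist $V^t$ over $\C(t)$ satisfies the conclusion of Proposition \ref{twist}. There is also a smooth projective rational threefold with this property.
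\end{lemm}

\begin{proof}
The families 1-3, 1-4, 1-5, 1-12, 2-6, 2-8 and 3-1 contain, respectively, the double covers of
$$Z=V_3,\quad V_4,\quad V_5,\quad \PP^3,\quad W,\quad V_7,\quad (\PP^1)^3$$
branched along a smooth $D\in|-K_Z|$. Here $\dim H^4(Z)=\rho(Z)\leq3$. By the Noether--Lefschetz theorem, a very general $D$ is a $K3$ surface with $\rho(D)=\rho(Z)$, so (\ref{ineq}) holds.

The families 1-1, 1-2 and 2-2 contain the double covers of $\PP^3$, $Q$ and $\PP^1\times\PP^2$ branched in degrees $6$, $4$ and $(2,4)$. In these cases $b_2(D)-\rho(D)\geq2p_g(D)\geq6$, and (\ref{ineq}) holds again.

A member of 1-11 is a hypersurface $w^2=f$ of degree $6$ in $\PP(1,1,1,2,3)$. Take for $Z$ the complement of the vertex in $\PP(1,1,1,2)$. It is a line bundle over $\PP^2$, so $\dim H^4(Z)=1$. It contains the projective surface $D=\{f=0\}$, which has $p_g=3$. Proposition \ref{twist} gives a class on the complement of a point in the smooth threefold $w^2=tf$, and this class extends by purity.

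For 2-1 and 2-3, blow up in $V_1$ or $V_2$ a smooth intersection of two members of $|-\frac12K|$. This curve is stable under the involution, and we pull back the class already constructed.

Finally, let $g$ be a very general plane sextic form, and let $V$ be the conic bundle $y_1^2=y_2^2+gz^2$ over $\PP^2$. It has a section, so it is rational. It is a double cover of a $\PP^1$-bundle $Z$ over $\PP^2$, branched along the $K3$ surface $y_2^2+gz^2=0$ of Picard number $1$. As $21>2$, Proposition \ref{twist} applies.
\end{proof}

\subsection{Deformation and removal of the vertical residues}

The classes just constructed may have residues along special fibers, and they live on special members of the families. We deal with both points by changing the base curve.

Let $\mathcal Y\to T$ be a smooth projective morphism of smooth complex varieties, with connected fibers, and let $\eta\in H^3(\mathcal Y)$. We say that a smooth connected curve $\Gamma$, with a rational map to $T$, \emph{detects} $\eta$ if the pull-back of $\eta$ to the function field of $\Gamma\times_T\mathcal Y$ is nonzero. The following specialization lemma is standard (compare \cite{CT19}).

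\begin{lemm}\label{special}
Let $\mathcal C\to\Lambda$ be a smooth family of connected quasi-projective curves over a smooth connected curve, with a morphism $\mathcal C\to T$. If one fiber $\mathcal C_0$ detects $\eta$, then so does the very general fiber.
\end{lemm}

\begin{proof}
All the data are defined over a countable algebraically closed field, over which the very general fiber is isomorphic to the geometric generic fiber. If this fiber does not detect $\eta$, then, after a finite base change of $\Lambda$, the class $\eta$ vanishes in the function field of $\mathcal C\times_T\mathcal Y$. This variety is still smooth, and contains $\mathcal C_0\times_T\mathcal Y$ as a prime divisor. By \cite{BlO}, $\eta$ vanishes on the local ring of this divisor, hence on its residue field. This is a contradiction.
\end{proof}

\begin{prop}\label{global}
Let $U$ be a nonempty open subset of a smooth projective connected curve $\Gamma_1$, with $U\neq\Gamma_1$. Let $\mathcal Y\to U$ be a smooth projective family of rationally connected threefolds, and let $\eta\in H^3(\mathcal Y)$ be nonzero in $H^3(\C(\mathcal Y))$. Then there is a finite cover $\Gamma\to\Gamma_1$, with even ramification indices over $\Gamma_1\setminus U$, such that $Z^4(X)$ has an element of order $2$ for every smooth projective model $X$ of $\Gamma\times_{\Gamma_1}\mathcal Y$.
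\end{prop}

\begin{proof}
Put $k_1=\C(\Gamma_1)$. On the geometric generic fiber, $\eta$ defines an unramified class, which is zero by Theorem \ref{ctv}. So there is a finite Galois extension $k_2/k_1$, of degree $n$ say, such that $\eta$ vanishes in the field $k_2\otimes_{k_1}\C(\mathcal Y)$.

Choose $g\in k_1$ having a simple pole at each point of $\Gamma_1\setminus U$, and possibly other poles. Consider the covers
$$\Gamma_\lambda:\quad s^{2n}=1+\lambda g,\qquad\lambda\in\C.$$
For $\lambda\neq0$, the smooth projective model of $\Gamma_\lambda$ is totally ramified over $\Gamma_1\setminus U$, hence connected. For $\lambda=0$, the cover has the reduced component $s=1$, which detects $\eta$. Remove from the total space the other components of this fiber, the poles of $g$, and the locus $s=0$. Lemma \ref{special} then shows that $\Gamma:=\Gamma_\lambda$ detects $\eta$ for very general $\lambda$.

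Since $Z^4$ is a birational invariant, we may assume that $X$ maps to $\Gamma$ and agrees with the pulled-back family over $U$. Let $\xi\neq0$ be the image of $\eta$ in $H^3(\C(X))$. It has no residue along the divisors which meet the part of $X$ over $U$. Any other prime divisor $\Delta$ lies over a point $x\in\Gamma$ above $\Gamma_1\setminus U$.

The henselization of $k_1$ at a point has exactly one extension of each degree, and the local degrees of $k_2/k_1$ divide $n$. Hence $k_2$ embeds over $k_1$ in the henselization of $\C(\Gamma)$ at $x$, and so in the henselization of $\C(X)$ at $\Delta$. Thus $\xi$ vanishes in this last field, and its residue along $\Delta$ is zero. Therefore $\xi$ gives an element of order $2$ in $\Hnr(\C(X)/\C,\Q/\Z)$, which is $Z^4(X)$ by Theorem \ref{ctv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
We begin with (ii) and (iii). Let $V$ be as in Lemma \ref{members}. Spread out $V^t$ and its class over an open set $U\subset\PP^1\setminus\{0,\infty\}$, and apply Proposition \ref{global}. The function $t$ has even valuation at every point of $\Gamma$, so $\sqrt t$ defines an \'etale double cover $\Gamma'\to\Gamma$. We can then take
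$$X=(\Gamma'\times V)/(\Z/2),$$
which is smooth over $\Gamma$, with all fibers isomorphic to $V$.

We now prove (i). Let $Y$ be exceptional, and let $V$ be the member of the same family given by Lemma \ref{members}, with its class $\eta_0\in H^3(V^t)$. For $m$ large, let $T_0$ be the open subscheme of the Hilbert scheme parameterizing the members of this family embedded by $|-mK|$. It is connected, and it is smooth because the normal bundles have no $H^1$, by Kodaira--Nakano vanishing. So $T_0$ is irreducible.

The threefold $V^t$ and the function $t$ define a point $\tau$ of $T_0\times\mathbb A^1$ with residue field $\C(t)$, over which the fiber of the universal family is $V^t$. By proper base change, $\eta_0$ extends over the henselization at $\tau$. Hence there are an irreducible affine \'etale neighborhood $T$ of $\tau$, with the same residue field at $\tau$, and a class $\eta\in H^3(\mathcal Y)$ restricting to $\eta_0$, where $\mathcal Y\to T$ is the induced family.

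Choose projective compactifications of $T$ and $T_0$ such that $\bar T$ is smooth and maps to $\bar T_0$. This map is surjective, so there is a point $p\in\bar T$ over a point of $T_0$ corresponding to $Y$. The closure $C_0$ of $\tau$ in $\bar T$ is a curve which detects $\eta$.

For $N$ large, we can find $\dim T-1$ hypersurfaces of degree $N$ in $\bar T$ which contain $C_0$ and $p$, and which meet transversally at $\tau$. On the other hand, $\dim T-1$ general hypersurfaces of degree $N$ through $p$ cut out a smooth connected curve. Join the two systems of equations by a line. The resulting family of intersections is smooth over this line at $\tau$, so an open neighborhood of $\tau$ in it satisfies the hypotheses of Lemma \ref{special}. We obtain a smooth projective connected curve $\Gamma_1\subset\bar T$ which passes through $p$ and detects $\eta$.

Apply Proposition \ref{global} with $U=\Gamma_1\cap T$, and let $\Gamma\to\Gamma_1$ be the resulting cover. The universal family pulls back to a smooth projective family over the preimage of $T_0$ in $\Gamma$, and its fibers over $p$ are isomorphic to $Y$. Any smooth projective compactification $X\to\Gamma$ of this family has the required properties.
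\end{proof}

\begin{rema}
The twist of the rational threefold in Lemma \ref{members} is birational to a conic bundle of norm type over $\PP^2_{\C(t)}$ with sextic discriminant. So Proposition \ref{quartic} becomes false in degree $6$.
\end{rema}

\end{document}
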